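\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}

\title{Covering radius of higher-order Reed--Muller codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}
\newtheorem{lemmaA}{Lemma}
\renewcommand{\thelemmaA}{A.\arabic{lemmaA}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\rk}{\mathrm{rk}}

\begin{document}

\maketitle

\begin{abstract}
In this article, we study how far a Boolean function of $m$ variables can be from all polynomials of degree at most $r$. The largest possible distance is the covering radius of the Reed--Muller code $\RM(r,m)$, which we write as $2^{m-1}-K_r(m)2^{m/2-1}$. Bent functions show that $K_1(m)$ is bounded. For fixed $r\geq 2$, the known estimates leave $K_r(m)$ anywhere between a constant and a multiple of $m^{r/2}$. We prove that $K_r(m)\geq c_r m^{(r-1)/2}$ for every $r\geq 2$. Hence, bent functions have no higher-order analogue, even up to a constant factor, and the second term of the covering radius is determined within a factor of order $\sqrt m$. To this end, we project a random codeword onto the direction of the given function and compare its moments with the Gaussian ones, up to an order far beyond the dual distance of the code. We also treat the corresponding problem for quantum states, and show that every pure state of $n$ qubits has stabilizer fidelity at least $n2^{-n}/9$.
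\end{abstract}

\section{Introduction}

The Reed--Muller code $\RM(r,m)$ consists of the functions $\F^m\to\F$ given by polynomials of degree at most $r$. Its covering radius $\rho(r,m)$ is the largest Hamming distance from a Boolean function to this code. In cryptography, the same number is known as the maximal nonlinearity of order $r$ \citep[see][]{cohen1997,carlet2021}. For fixed $r$ and large $m$, it is close to $2^{m-1}$, and the problem is to find the size of the quantity $K_r(m)$ defined by
$$\rho(r,m)=2^{m-1}-K_r(m)\,2^{m/2-1}.$$
The case $r=1$ is well understood. Parseval's identity gives $K_1(m)\geq 1$, the bent functions of \cite{rothaus1976} attain equality for even $m$, and \cite{schmidt2019} proved that $K_1(m)\to 1$ along all $m$.

Much less is known for $r\geq 2$. The sphere covering bound gives $K_r(m)=O(m^{r/2})$, and this is the behaviour of a random function \citep{schmidt2016}. In the other direction, \cite{cohen1992} obtained $K_r(m)\geq(1+\sqrt2)^{r-1}-o(1)$. \cite{carlet2007} analyzed power sums of the correlations with quadratic polynomials and improved this to
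$$K_r(m)\geq\sqrt{15}\,(1+\sqrt2)^{r-2}-o(1).$$
As far as we know, this has remained the best asymptotic bound. In particular, it has been open whether $K_r(m)$ stays bounded as $m$ grows, that is, whether some functions are essentially as far from polynomials of degree $r$ as bent functions are from affine ones. General bounds based on the dual distance \citep{tietavainen1990} cannot decide this, because the dual distance $2^{r+1}$ of $\RM(r,m)$ does not grow with $m$. A parallel gap appears in quantum information. \cite{liu2022} placed the smallest stabilizer fidelity of a state of $n$ qubits between the orders $2^{-n}$ and $n^22^{-n}$, and pointed out its relation to $\rho(2,n)$.

In this article, we show that $K_r(m)$ is unbounded for every $r\geq2$, and that it grows at least like $m^{(r-1)/2}$. We regard the correlation between a function and a random polynomial as a one-dimensional projection of a random codeword. If this projection has at least the Gaussian moments up to order $2t$, it must take a value of order $\sqrt t$. In Section 2, we state two results of this kind, with $t$ of order $m^{r-1}$. For $r=2$, the polynomial is uniformly distributed and the function is required to have a small Gowers norm. For $r\geq3$, the distribution of the polynomial is adapted to the function, and no assumption is needed. In Section 3, we deduce the bound on the covering radius. For $r=2$, this step uses the inverse theorem of \cite{gowers2025}. In the same section, we improve the lower bound on the stabilizer fidelity by a factor of order $n$. Section 4 discusses the gap that remains. The proofs, together with the statements of the results that we quote, are collected in the Appendix.

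\section{Projections of a random codeword}

We identify a Boolean function with its sign version $f:\F^m\to\{\pm1\}$. For a polynomial $P$, let
$$S_f(P)=2^{-m/2}\sum_{x\in\F^m}f(x)(-1)^{P(x)}.$$
This is the projection of the vector $(-1)^P$ onto the unit vector $2^{-m/2}f$. We write $(2t-1)!!=1\cdot3\cdots(2t-1)$ for the moment of order $2t$ of a standard normal variable. The following proposition collects the standard facts that link these projections to the covering radius.

\begin{prop}\label{basic}
For $r,m\geq1$, the following statements hold.
\begin{itemize}
\item[(a)] $K_r(m)=\min_f\max_{P\in\RM(r,m)}|S_f(P)|$.
\item[(b)] $1\leq K_r(m)\leq\big\{2(\log 2)\sum_{i=0}^r\binom mi\big\}^{1/2}$.
\item[(c)] If $t\geq1$ and a random element $P$ of $\RM(r,m)$ satisfies $\E\,S_f(P)^{2t}\geq(2t-1)!!/4$, then $\max_{P\in\RM(r,m)}|S_f(P)|\geq\sqrt t/4$.
\end{itemize}
\end{prop}

Let us first take $P$ to be uniform on $\RM(2,m)$. Then the moments of $S_f(P)$ need not be close to the Gaussian ones. For example, if $f$ is constant, the eighth moment tends to $135$ and not to $105$. The deviation is governed by the Gowers norm \citep{gowers2001}, which is given by
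$$\|f\|_{U^3}^8=\E_{x,h_1,h_2,h_3}\prod_{\omega\in\{0,1\}^3}f(x+\omega_1h_1+\omega_2h_2+\omega_3h_3).$$
Here and below, a subscript of $\E$ indicates a uniform average. When this norm is exponentially small, the moments are Gaussian up to an order proportional to $m$, as the next theorem shows.

\begin{thm}\label{quad}
Let $0<\gamma\leq1$, and let $f:\F^m\to\{\pm1\}$ satisfy $\|f\|_{U^3}^4\leq2^{-\gamma m}$. If $P$ is uniform on $\RM(2,m)$, then for every integer $t$ with $1\leq t\leq\gamma m/200$,
$$\left|\frac{\E\,S_f(P)^{2t}}{(2t-1)!!}-1\right|\leq6\cdot2^{-\gamma m/200}.$$
\end{thm}

\begin{rem}
The proof expands the moment as a sum over self-orthogonal codes of length $2t$. Such expansions are familiar from the invariant theory of the Clifford group \citep{nebe2001,gross2021}. They were used by \cite{bittel2025} to show that the Clifford orbit of a state with large stabilizer entropy is an approximate design. There are about $2^{t^2/2}$ self-dual codes of length $2t$, so a common bound $2^{-cm}$ on the error terms would only reach $t$ of order $\sqrt m$. We go further by showing that the contribution of a code decays exponentially in $m$ times its distance from the codes that produce the Gaussian moment.
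\end{rem}

For $r\geq3$, we have more freedom in choosing the random polynomial. Split the variables as $x=(y,z)\in\F^k\times\F^n$, where $k$ is a small multiple of $m$, and consider
\begin{equation}\label{family}
P(y,z)=P_0(y,z)+\sum_{i=1}^nB_i(y)z_i.
\end{equation}
Here $B_1,\ldots,B_n$ are independent and uniform on $\RM(r-1,k)$, while $P_0$ is a fixed polynomial of degree at most three. We choose $P_0$ according to $f$, so that the restrictions of $f(-1)^{P_0}$ to the fibres $\{y\}\times\F^n$ are pseudorandom and nearly uncorrelated with each other. This leads to the following theorem.

\begin{thm}\label{higher}
For every $r\geq3$, there are constants $a_r>0$ and $m_r$ with the following property. If $m\geq m_r$ and $f:\F^m\to\{\pm1\}$, then $k$ and $P_0$ can be chosen so that the random polynomial \eqref{family} satisfies
$$\E\,S_f(P)^{2t}\geq\frac14(2t-1)!!\qquad\text{for all integers }1\leq t\leq a_rm^{r-1}.$$
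\end{thm}

\section{Bounds for the covering radius and the stabilizer fidelity}

For $r\geq3$, Theorem \ref{higher} and Proposition \ref{basic} immediately give a lower bound for $K_r(m)$. For $r=2$, a function that violates the assumption of Theorem \ref{quad}, with a suitable $\gamma$, has a much larger correlation with some quadratic polynomial by the inverse theorem of \cite{gowers2025}. So we obtain our main result.

\begin{thm}\label{main}
For every $r\geq2$, there is a constant $c_r>0$ such that $K_r(m)\geq c_rm^{(r-1)/2}$ for all $m\geq1$. Equivalently,
$$\rho(r,m)\leq2^{m-1}-c_r\,m^{(r-1)/2}\,2^{m/2-1}.$$
\end{thm}

Together with Proposition \ref{basic}(b), this locates the growth exponent of $K_r(m)$ in an interval of length $1/2$. We record this as a corollary.

\begin{cor}\label{exponent}
For every fixed $r\geq2$,
$$\frac{r-1}2\leq\liminf_{m\to\infty}\frac{\log K_r(m)}{\log m}\leq\limsup_{m\to\infty}\frac{\log K_r(m)}{\log m}\leq\frac r2.$$
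In particular, no sequence of Boolean functions with $m\to\infty$ has nonlinearity of order $r$ equal to $2^{m-1}-O(2^{m/2})$.
\end{cor}

\begin{rem}
We have not optimized the constants, and those given by the proofs are very small. So Theorem \ref{main} improves on the bound of \cite{carlet2007} only for large $m$. The proof for $r\geq3$ does not use the inverse theorem.
\end{rem}

\subsection{Stabilizer fidelity}

The Pauli group on $(\mathbb C^2)^{\otimes n}$ consists of the tensor products of the matrices $I,\sigma_x,\sigma_y,\sigma_z$, multiplied by $\pm1$ or $\pm i$. Its normalizer in the unitary group is the Clifford group. The images of a standard basis vector under the Clifford group are the stabilizer vectors. They include the normalized quadratic phases $2^{-n/2}(-1)^P$, $P\in\RM(2,n)$. Following \cite{bravyi2019}, the stabilizer fidelity of a unit vector $\psi$ is
$$F(\psi)=\max\big\{|\langle\psi,v\rangle|^2: v\text{ is a stabilizer vector}\big\}.$$
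Clearly $F(\psi)\geq2^{-n}$, and a random $\psi$ has $F(\psi)=O(n^22^{-n})$ \citep{liu2022}. The stabilizer vectors have more symmetry than the quadratic phases. Because of this, the analogue of Theorem \ref{main} has a short direct proof with an explicit constant.

\begin{thm}\label{stab}
For every $n\geq1$ and every unit vector $\psi\in(\mathbb C^2)^{\otimes n}$, we have $F(\psi)\geq n2^{-n}/9$.
\end{thm}

Consequently, the largest value of the magic measure $-\log_2F(\psi)$ lies between $n-2\log_2n-O(1)$ and $n-\log_2n+O(1)$.

\section{Discussion and conclusion}

We have shown that every Boolean function of $m$ variables agrees with some polynomial of degree at most $r$ on a fraction $1/2+\Omega_r(m^{(r-1)/2}2^{-m/2})$ of the inputs. This settles the question of whether $K_r(m)$ is bounded: it is so for $r=1$ and for no larger $r$.

We have not determined the exact order of $K_r(m)$. A factor of order $\sqrt m$ remains between Theorem \ref{main} and the sphere covering bound, and a factor of order $n$ remains for the stabilizer fidelity. Our proof of Theorem \ref{higher} stops at moments of order $m^{r-1}$, since it needs the values of a random polynomial of degree $r-1$ at most sets of $2t$ points to be largely independent. We expect that $m^{r/2}$ is the true order for $r\geq2$, but proving this seems to require a different argument. It would also be interesting to remove the inverse theorem from the quadratic case and to obtain constants that are useful for moderate $m$.

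\appendix
\section*{Appendix}

We use the following three results from the literature.

\begin{itemize}
\item[(F1)] (Polynomial inverse theorem; \citealp{gowers2025}.) There is an absolute constant $C_0\geq1$ such that every $f:\F^m\to\{\pm1\}$ satisfies
$$\max_{P\in\RM(2,m)}\big|\E_xf(x)(-1)^{P(x)}\big|\geq\big(\|f\|_{U^3}/2\big)^{C_0}.$$
\item[(F2)] (\citealp{wei1991,keevash2005}; see also \citealp{beneliezer2012}.) If $Z\subseteq\F^k$ has at least $2^\ell$ points, then the restrictions to $Z$ of the elements of $\RM(d,k)$ form a space of dimension at least $\sum_{i=0}^d\binom\ell i$.
\item[(F3)] (Matroid union theorem; see \citealp{oxley2011}.) In a matroid on $[j]=\{1,\ldots,j\}$ with rank function $\rk$, the maximum of $|I|+|J|$ over disjoint independent sets $I,J$ equals $\min_{Z\subseteq[j]}\{2\,\rk(Z)+|Z^c|\}$.
\end{itemize}

Let $V=\F^n$, $N=2^n$ and $\chi_\xi(z)=(-1)^{\xi\cdot z}$. For $f:V\to\mathbb R$, we use the unitary Fourier transform $\hat f(\xi)=N^{-1/2}\sum_zf(z)\chi_\xi(z)$. A \emph{shift} of $f$ is a function of the form $z\mapsto\pm\chi_\xi(z)f(z+h)$. The shifts of $\hat f$ are exactly the Fourier transforms of the shifts of $f$. For $f:V\to\{\pm1\}$, define
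$$p_f(h,\xi)=\big\{\E_zf(z)f(z+h)\chi_\xi(z)\big\}^2,\qquad u(f)=\E_h\max_\xi p_f(h,\xi).$$
Both are unchanged when $f$ is replaced by a shift. We have $\sum_\xi p_f(h,\xi)=1$ for every $h$. Also, $\|f\|_{U^3}^8=\E_h\sum_\xi p_f(h,\xi)^2$, and hence $u(f)\leq\|f\|_{U^3}^4$.

For a subspace $C\subseteq\F^j$, let $C\otimes V$ be the set of tuples $(x_1,\ldots,x_j)\in V^j$ all of whose $n$ coordinate vectors belong to $C$. It has $N^{\dim C}$ elements, and its annihilator is $C^\perp\otimes V$. Matrices over $\F$ act on tuples of elements of $V$ in the obvious way. For an invertible $t\times t$ matrix $O$ and functions $f_1,\ldots,f_t,g_1,\ldots,g_t$ on $V$, put
$$\Lambda_O(f;g)=\E_{x\in V^t}\prod_{a=1}^tf_a(x_a)\prod_{b=1}^tg_b\big((Ox)_b\big).$$
Finally, let $\tau(O)$ be the largest size of a set $A$ of columns for which there are two disjoint sets of rows $B_1,B_2$ such that the submatrices $O_{B_1,A}$ and $O_{B_2,A}$ are square and invertible. Note that $\tau(O)=0$ if and only if no column contains two ones, that is, if and only if $O$ is a permutation matrix.

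\begin{lemmaA}\label{box}
If all $f_a$ and $g_b$ take values in $\{\pm1\}$ and $u(g_b)\leq\epsilon\leq1$ for all $b$, then $|\Lambda_O(f;g)|\leq\epsilon^{\tau(O)/8}$.
\end{lemmaA}

\begin{proof}[\bf Proof]
Let $A,B_1,B_2$ attain $\tau=\tau(O)$, and let $H(x)=\prod_bg_b((Ox)_b)$. We regard $V^A$ and $V^{A^c}$ as subspaces of $V^t$. The product of the $f_a$ is a function of $x_A$ times a function of $x_{A^c}$. So two applications of the Cauchy--Schwarz inequality give
$$|\Lambda_O(f;g)|^4\leq\E_{h\in V^A,\,h'\in V^{A^c}}\E_x\,H(x)H(x+h)H(x+h')H(x+h+h').$$
Since $Ox$ is uniform on $V^t$, the inner average equals
$$\prod_{b=1}^t\sum_{\xi_b\in V}p_{g_b}\big((Oh)_b,\xi_b\big)\chi_{\xi_b}\big((Oh')_b\big).$$
The average over $h'$ keeps exactly those $\xi=(\xi_1,\ldots,\xi_t)$ for which $\zeta=O^T\xi$ lies in $V^A$. Therefore,
$$|\Lambda_O(f;g)|^4\leq\E_{h\in V^A}\sum_{\zeta\in V^A}\prod_{b=1}^tp_{g_b}\big((Oh)_b,(O^{-T}\zeta)_b\big).$$
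Choose a set $B_0$ of $\tau$ rows such that $(O^{-T})_{B_0,A}$ is invertible. Bound each factor with $b\notin B_0$ by its maximum over the second argument. The product of the factors with $b\in B_0$ sums to one over $\zeta$. Hence,
$$|\Lambda_O(f;g)|^4\leq\E_{h\in V^A}\prod_{b\notin B_0}\max_\xi p_{g_b}\big((Oh)_b,\xi\big).$$
One of the sets $B_1\setminus B_0$ and $B_2\setminus B_0$ has at least $\tau/2$ elements. For $b$ in that set, the variables $(Oh)_b$ are independent and uniform on $V$. All other factors are at most one, so the right side is at most $\epsilon^{\tau/2}$.
\end{proof}

\begin{lemmaA}\label{structure}
Every invertible matrix $O$ over $\F$ can be written as $O=M+L$, where each column of $M$ contains at most one nonzero entry and $L$ has rank at most $3\tau(O)$.
\end{lemmaA}

\begin{proof}[\bf Proof]
Let $A,B_1,B_2$ attain $\tau(O)$, and let $T$ be the set of rows outside $B_1\cup B_2$. Fix a column $a\notin A$. For $i=1,2$, add a combination of the columns in $A$ to column $a$ so that the resulting vector $w_i$ vanishes on $B_i$. For $b\in T$, the matrix $O_{B_i\cup\{b\},A\cup\{a\}}$ is invertible if and only if $w_i(b)=1$. By the maximality of $A$, there are no distinct $b_1,b_2\in T$ with $w_1(b_1)=w_2(b_2)=1$. So one of $w_1,w_2$ has at most one nonzero entry on $T$.

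Let $W$ be the span of the columns in $A$ and the unit vectors indexed by $B_1\cup B_2$. We have shown that every column of $O$ differs from an element of $W$ in at most one entry. Since $\dim W\leq3\tau(O)$, the lemma follows.
\end{proof}

\begin{lemmaA}\label{decay}
Let all $f_a$ and $g_b$ take values in $\{\pm1\}$. Suppose that, for all $a$ and $b$, we have $u(g_b)\leq N^{-1/4}$, and $|\E_zf_a(z)\tilde g(z)|\leq N^{-1/4}$ for every shift $\tilde g$ of $g_b$. Then $|\Lambda_O(f;g)|\leq N^{-t/640}$ for every invertible $t\times t$ matrix $O$.
\end{lemmaA}

\begin{proof}[\bf Proof]
If $\tau(O)\geq t/20$, this follows from Lemma \ref{box}. Otherwise, write $O=M+L$ as in Lemma \ref{structure}, where $L$ has rank $\nu\leq3t/20$. The matrix $M$ has rank at least $t-\nu$, so it has at least $t-\nu$ nonzero rows. It contains at most $t$ ones in total. Hence, at least $t-2\nu$ rows $b$ contain exactly one nonzero entry, say in column $a(b)$. That column has no other nonzero entry.

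Factor $L=L_1L_2$, where $L_2$ has $\nu$ rows, and insert the identity
$$1=\sum_{c\in V^\nu}\mathbf 1[L_2x=c]=\sum_{c\in V^\nu}\E_{\omega\in V^\nu}\prod_{i=1}^\nu\chi_{\omega_i}\big((L_2x)_i+c_i\big)$$
into the definition of $\Lambda_O$. On the event $L_2x=c$, we may replace $Ox$ by $Mx+L_1c$. It follows that $|\Lambda_O(f;g)|$ is at most $N^\nu$ times the largest absolute value of an average of the form
$$\E_{x\in V^t}\prod_af_a(x_a)\chi_{\xi_a}(x_a)\prod_bg_b\big((Mx)_b+h_b\big).$$
For each of the rows $b$ found above, the variable $x_{a(b)}$ occurs only in the factors indexed by $a(b)$ and $b$. Its average contributes at most $N^{-1/4}$. Thus,
$$|\Lambda_O(f;g)|\leq N^{\nu-(t-2\nu)/4}\leq N^{9t/40-t/4}=N^{-t/40}.\qedhere$$
\end{proof}

Recall that a code $C$ is self-orthogonal if $C\subseteq C^\perp$, and self-dual if $C=C^\perp$. Every self-orthogonal binary code of length $2t$ is contained in a self-dual one, which has dimension $t$.

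\begin{lemmaA}\label{crude}
Let $f:V\to\{\pm1\}$, and let $Q$ be uniform on $\RM(2,n)$. Let $\mathcal V$ be the union of the sets $C\otimes V$ over all self-orthogonal codes $C\subseteq\F^{2t}$. Then
$$\E\,S_f(Q)^{2t}=N^{-t}\sum_{x\in\mathcal V}\prod_{i=1}^{2t}f(x_i)\leq2^{2t^2}.$$
\end{lemmaA}

\begin{proof}[\bf Proof]
The expectation of $(-1)^{Q(x_1)+\cdots+Q(x_{2t})}$ is one if every monomial of degree at most two sums to zero over $x_1,\ldots,x_{2t}$, and it is zero otherwise. This condition says that the coordinate vectors of the tuple are orthogonal to each other and to themselves. That proves the identity. For the inequality, note that $\mathcal V$ is covered by at most $2^{2t^2}$ sets $C\otimes V$ with $\dim C=t$.
\end{proof}

In the next two lemmas, and in the proof of Theorem \ref{higher}, we fix
$$\delta=1/20000,\qquad\eta=\delta^2/16.$$

\begin{lemmaA}\label{twist}
Let $n$ be sufficiently large, let $k\leq n$, and let $f:\F^k\times V\to\{\pm1\}$. Then there is a polynomial $P_0$ of degree at most three such that the functions $f_y(z)=f(y,z)(-1)^{P_0(y,z)}$ have the following properties.
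\begin{itemize}
\item[(i)] $|\hat f_y(\xi)|\leq N^\eta$ for all $y$ and $\xi$.
\item[(ii)] $|\E_zf_y(z)f_{y'}(z+h)\chi_\xi(z)|\leq N^{-1/4}$ for all $\xi$, whenever $y\neq y'$ or $h\neq0$.
\item[(iii)] $u(f_y)\leq N^{-1/4}$ for all $y$.
\end{itemize}
\end{lemmaA}

\begin{proof}[\bf Proof]
Take $P_0$ uniform on $\RM(3,k+n)$ and put $q=\lceil2/\eta\rceil$. The law of $P_0$ does not change if we add an independent random polynomial of degree at most three. Adding a uniform quadratic polynomial $Q(z)$ and using Lemma \ref{crude}, we see that $\hat f_y(\xi)$ has $L^{2q}$ norm at most $2^q$.

Now let $D=\sum_zf_y(z)f_{y'}(z+h)\chi_\xi(z)$. If $y\neq y'$, add the product of $Q(z)$ and an affine function on $\F^k$ that equals one at $y$ and zero at $y'$. This multiplies the summand by $(-1)^{Q(z)}$, so $D$ has $L^{2q}$ norm at most $2^qN^{1/2}$. If $y=y'$ and $h\neq0$, choose a linear form $\lambda$ on $V$ with $\lambda(h)=1$. Add $\lambda(z)Q(z)$, where $Q$ is now a uniform quadratic polynomial on the quotient $V/\{0,h\}$. Again the summand is multiplied by $(-1)^{Q(z)}$. On each of the hyperplanes $\lambda=0$ and $\lambda=1$, $Q$ is a uniform quadratic polynomial in $n-1$ variables. So, in both cases, $D$ has $L^{2q}$ norm at most $2^{q+1}N^{1/2}$.

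By Markov's inequality and the union bound, the probability that (i) or (ii) fails is at most
$$N^2\cdot2^{2q^2}N^{-2q\eta}+N^4\cdot2^{2q(q+1)}N^{-q/2}.$$
This is less than one for large $n$. Finally, (ii) gives $u(f_y)\leq N^{-1}+N^{-1/2}$, which implies (iii).
\end{proof}

\begin{lemmaA}\label{code}
Let the functions $f_y$ be as in Lemma \ref{twist}, and let $y_1,\ldots,y_j$ be distinct. Let $U\subseteq\F^j$ be a subspace of dimension $R\geq(1/2-\delta)j$, and let $(\xi_1,\ldots,\xi_j)$ be uniform on a coset of $U\otimes V$. Then
$$\Big|\E\prod_{i=1}^j\hat f_{y_i}(\xi_i)\Big|\leq N^{-\delta j}.$$
\end{lemmaA}

\begin{proof}[\bf Proof]
Denote the expectation by $\Gamma$. If we expand the Fourier transforms, only the tuples in $U^\perp\otimes V$ survive, each with a coefficient $\pm N^{-j/2}$. Hence,
\begin{equation}\label{dual}
|\Gamma|\leq N^{j/2-\dim U}.
\end{equation}
This bound holds for every subspace, whatever its dimension. It proves the lemma when $R\geq(1/2+\delta)j$. So assume that $R<(1/2+\delta)j$, and consider the matroid on $[j]$ in which $\rk(Z)$ is the dimension of the projection of $U$ onto the coordinates in $Z$. We distinguish two cases.

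\medskip\noindent
\textbf{Case 1:} Some $Z\subseteq[j]$ satisfies $2\,\rk(Z)+|Z^c|\leq(1-6\delta)j$. Given $(\xi_i)_{i\in Z}$, the other variables are uniform on a coset of $U'\otimes V$, where $U'\subseteq\F^{Z^c}$ has dimension
$$R-\rk(Z)\geq|Z^c|/2+2\delta j.$$
Use Lemma \ref{twist}(i) for the factors in $Z$ and \eqref{dual} for the others. This gives $|\Gamma|\leq N^{\eta j-2\delta j}\leq N^{-\delta j}$.

\medskip\noindent
\textbf{Case 2:} There is no such $Z$. By (F3), there are disjoint independent sets $I,J$ with $|I|+|J|>(1-6\delta)j$. We may assume that $I$ is a basis, by extending it and removing the added elements from $J$. Then $t=|J|>(1/2-7\delta)j\geq j/3$. The tuple $\xi_I$ is uniform on $V^I$, and every other $\xi_i$ is a fixed $\F$-linear combination of its entries plus a constant. Since $J$ is independent, the matrix that expresses $\xi_J$ through $\xi_I$ has rank $t$. Choose $I'\subseteq I$ such that its columns in $I'$ form an invertible $t\times t$ matrix $O$.

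Fewer than $14\delta j$ indices lie outside $I'\cup J$. For each of them, write $\hat f_{y_i}$ as a combination of characters, whose coefficients have absolute sum $N^{1/2}$. A character of $\xi_i$ is, up to sign, a product of characters of the entries of $\xi_I$. After conditioning on $\xi_{I\setminus I'}$, we therefore get
$$|\Gamma|\leq N^{7\delta j}\max|\Lambda_O(\hat\phi;\hat\psi)|,$$
where the maximum is over all shifts $\phi_a$ of $f_{y_a}$ ($a\in I'$) and $\psi_b$ of $f_{y_b}$ ($b\in J$). By Parseval's identity on $V^t$, we have $\Lambda_O(\hat\phi;\hat\psi)=\Lambda_{O^{-T}}(\phi;\psi)$. The points $y_i$ are distinct, so parts (ii) and (iii) of Lemma \ref{twist} verify the assumptions of Lemma \ref{decay}. Thus,
$$|\Gamma|\leq N^{7\delta j-j/1920}\leq N^{-\delta j}.\qedhere$$
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{basic}]
\text{ }
\begin{itemize}
\item[(a)] The functions $f$ and $(-1)^P$ differ at $2^{m-1}-2^{m/2-1}S_f(P)$ points, and $S_f(P+1)=-S_f(P)$.
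\item[(b)] The average of $S_f(P)^2$ over the linear forms $P$ is one, which gives the lower bound. For a uniformly random $f$, Hoeffding's inequality shows that $\max_PS_f(P)>K$ has probability at most $|\RM(r,m)|e^{-K^2/2}$. This is less than one as soon as $K$ exceeds the stated upper bound.
\item[(c)] Since $(2t-1)!!\geq t!\geq(t/e)^t$, the maximum is at least $4^{-1/(2t)}\sqrt{t/e}\geq\sqrt t/4$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{quad}]
Here we take $n=m$, so that $u(f)\leq N^{-\gamma}$. For a self-orthogonal code $C\subseteq\F^{2t}$, define
$$W_C=N^{-t}\sum_{x\in C\otimes V}\prod_{i=1}^{2t}f(x_i),\qquad c(C)=\sum_{C'\supseteq C}\mu(C,C').$$
The second sum is over self-orthogonal codes $C'$, and $\mu(C,C')=(-1)^d2^{d(d-1)/2}$, with $d=\dim C'-\dim C$, is the M\"obius function of the lattice of subspaces. For any subspace $C_*$, the sum of $c(C)$ over the self-orthogonal codes $C\supseteq C_*$ is one if $C_*$ is self-orthogonal, and zero otherwise. Apply this to the span of the coordinate vectors of a tuple. By Lemma \ref{crude}, we obtain
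\begin{equation}\label{expansion}
\E\,S_f(P)^{2t}=\sum_Cc(C)W_C.
\end{equation}
If $\dim C=t-s$, then
$$|c(C)|\leq\sum_{d=0}^s2^{2td}\,2^{d(d-1)/2}\leq2^{4st},$$
and $c(C)=1$ when $s=0$.

For each self-dual code, fix an information set. Its complement is also an information set. So, after reordering the coordinates, the code takes the form $\{(v,Ov):v\in\F^t\}$ with $O$ invertible. We call $\tau(O)$ the type of the code. The codes of type zero are those that consist of all vectors which are constant on the pairs of a perfect matching of $[2t]$. There are $(2t-1)!!$ of them, and each has $c(C)W_C=1$. They give the main term.

By Lemma \ref{structure}, the number of self-dual codes of type $\tau\geq1$ is at most
$$2^{2t}\,(t+1)^t\,2^{6\tau t}\leq2^{11\tau t}(2t-1)!!.$$
The three factors on the left account for the information set, the matrix $M$ and the matrix $L$, and we have used $(t+1)^t\leq e^{t+1}t!\leq2^{3t}(2t-1)!!$. The bound on the right is also valid for $\tau=0$.

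Now let $C$ be any other code in \eqref{expansion}. It has some codimension $s$ in a self-dual code $C'$ of some type $\tau$, where $(\tau,s)\neq(0,0)$. Each $C'$ has at most $2^{st}$ subcodes of codimension $s$. Trivially, $|W_C|\leq N^{-s}$. Moreover,
$$\mathbf 1[x\in C\otimes V]=\mathbf 1[x\in C'\otimes V]\;\E_{\zeta\in C^\perp\otimes V}\prod_{i=1}^{2t}\chi_{\zeta_i}(x_i).$$
So $W_C$ is an average of forms $\Lambda_O$ evaluated at shifts of $f$, where $O$ is the matrix of $C'$. Lemma \ref{box} gives $|W_C|\leq N^{-\gamma\tau/8}$. Taking the geometric mean of the two bounds, we get $|W_C|\leq N^{-\gamma(\tau+s)/16}$.

Put $\theta=2^{11t}N^{-\gamma/16}$. Since $1\leq t\leq\gamma m/200$, we have $\theta\leq2^{-\gamma m/200}\leq1/2$. Hence,
$$\left|\frac{\E\,S_f(P)^{2t}}{(2t-1)!!}-1\right|\leq\sum_{(\tau,s)\neq(0,0)}2^{11\tau t+5st}N^{-\gamma(\tau+s)/16}\leq\frac1{(1-\theta)^2}-1\leq6\theta.\qedhere$$
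\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{higher}]
Set $k=\lfloor\delta m/2\rfloor$, $n=m-k$ and $\ell=\lfloor\delta k/4\rfloor$. For large $m$, we have $k\leq n$ and
\begin{equation}\label{sizes}
N^\eta\leq2^{\delta k/4},\qquad N^\delta\geq2^k.
\end{equation}
We prove the claim for all $t$ with $2\leq2t\leq\binom\ell{r-1}$. This suffices, since $\binom\ell{r-1}$ is of order $m^{r-1}$. Choose $P_0$ by Lemma \ref{twist}, and write $B(y)=(B_1(y),\ldots,B_n(y))$. Then
$$S_f(P)=2^{-k/2}\sum_{y\in\F^k}G(y),\qquad\text{where }G(y)=\hat f_y(B(y)).$$
We have $|G(y)|\leq N^\eta$. Also, $\E\,G(y)^2=1$, because $B(y)$ is uniform on $V$. For a tuple $Y$ of points of $\F^k$, let $G_Y$ be the product of $G$ over its entries. Call $Y$ even if every point occurs in it an even number of times. In that case, $G_Y\geq0$. For even $w\geq0$, define
$$M_w=2^{-kw/2}\sum_{Y\text{ even, of length }w}\E\,G_Y=\E\Big(2^{-k/2}\sum_y\varepsilon_yG(y)\Big)^w,$$
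where the $\varepsilon_y$ are independent uniform signs, independent of $B$. Since $M_2=1$, Lyapunov's inequality gives $M_w\leq M_{2t}$ for all even $w\leq2t$.

\medskip\noindent
\textbf{Step 1: Even tuples.} Let $\alpha_y=2^{-k}G(y)^2$ and $\sigma^2=\sum_y\alpha_y$. Then $\E\,\sigma^2=1$, and $\alpha_y\leq2^{-k/2}$ by \eqref{sizes}. Keep only the tuples that consist of $t$ distinct points, each occurring twice. Summing over these points one at a time, and then using Jensen's inequality, we get
\begin{equation}\label{mainterm}
\frac{M_{2t}}{(2t-1)!!}\geq\E\sum_{y_1,\ldots,y_t\text{ distinct}}\alpha_{y_1}\cdots\alpha_{y_t}\geq\E\big(\sigma^2-t2^{-k/2}\big)_+^t\geq\big(1-t2^{-k/2}\big)^t\geq\frac12
\end{equation}
for large $m$, because $t\leq m^{r-1}$.

\medskip\noindent
\textbf{Step 2: A conditional estimate.} Let $1\leq j\leq2t$, and fix a tuple $Y$ of length $2t-j$. Let $\mathcal F_Y$ be the $\sigma$-field generated by the values of $B$ at the points of $Y$. We claim that
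\begin{equation}\label{conditional}
2^{-kj/2}\sum_X\big|\E(G_X\mid\mathcal F_Y)\big|\leq\theta^j,\qquad\text{where }\theta=2^{2-\delta k/2},
\end{equation}
and the sum is over all tuples $X$ of $j$ distinct points of $\F^k$. These points are allowed to occur in $Y$.

Let $U_X\subseteq\F^j$ consist of the evaluations on $X$ of those polynomials in $\RM(r-1,k)$ that vanish on $Y$. Given $\mathcal F_Y$, the tuple of values of $B$ on $X$ is uniform on a coset of $U_X\otimes V$. By Lemma \ref{code} and \eqref{sizes}, the tuples with $\dim U_X\geq(1/2-\delta)j$ contribute at most $2^{kj/2}N^{-\delta j}\leq2^{-kj/2}$ to the left side of \eqref{conditional}.

We count the remaining tuples by a rank argument of the kind used by \cite{beneliezer2012}. Let $e(y)$ be the functional that evaluates elements of $\RM(r-1,k)$ at $y$. Then $\dim U_X$ is the rank of $\{e(y):y\in X\}$ modulo the span of $\{e(y):y\in Y\}$. Suppose that this rank is less than $(1/2-\delta)j$. The positions of a basis can be chosen in at most $2^j$ ways, and the points in those positions in at most $2^{(1/2-\delta)kj}$ ways. Every other point of $X$ lies in the set $Z$ of those $y$ for which $e(y)$ is in the span of the functionals of $Y$ and of the basis points. The restrictions of $\RM(r-1,k)$ to $Z$ form a space of dimension at most $2t\leq\binom\ell{r-1}$. So (F2) gives $|Z|<2^\ell$. Since $|G_X|\leq N^{\eta j}$, these tuples contribute at most
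$$2^{-kj/2}\cdot2^j\cdot2^{(1/2-\delta)kj}\cdot2^{\ell j}\cdot N^{\eta j}\leq\big(2^{1-\delta k/2}\big)^j.$$
Adding the two contributions proves \eqref{conditional}.

\medskip\noindent
\textbf{Step 3: Tuples that are not even.} Consider a tuple of length $2t$ in which exactly $j>0$ points occur an odd number of times. Then $j$ is even. Select one occurrence of each of these points. The selected positions carry a tuple $X$ of distinct points, and the other positions carry an even tuple $Y$. Since $G_Y$ is non-negative and $\mathcal F_Y$-measurable,
$$|\E\,G_XG_Y|\leq\E\big\{G_Y\,|\E(G_X\mid\mathcal F_Y)|\big\}.$$
Sum this over the selected positions, over $X$ and over $Y$. By \eqref{conditional},
$$\big|\E\,S_f(P)^{2t}-M_{2t}\big|\leq\sum_{j=2,4,\ldots,2t}\binom{2t}j\theta^jM_{2t-j}\leq\big\{(1+\theta)^{2t}-1\big\}M_{2t}.$$
As $\theta$ is exponentially small in $m$ and $t\leq m^{r-1}$, the right side is at most $M_{2t}/2$ for large $m$. Together with \eqref{mainterm}, this gives $\E\,S_f(P)^{2t}\geq(2t-1)!!/4$.
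\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Since $K_r(m)\geq1$, it is enough to consider large $m$. For $r\geq3$, the polynomial \eqref{family} has degree at most $r$. So the result follows from Theorem \ref{higher} with $t=\lfloor a_rm^{r-1}\rfloor$ and Proposition \ref{basic}.

Let $r=2$ and fix $f$. If $|S_f(P)|>2^{m/4}$ for some $P\in\RM(2,m)$, there is nothing to prove. Otherwise, (F1) gives $\|f\|_{U^3}^4\leq16\cdot2^{-m/C_0}$. For large $m$, this is at most $2^{-\gamma m}$ with $\gamma=1/(2C_0)$. Theorem \ref{quad} with $t=\lfloor\gamma m/200\rfloor$ then gives $\E\,S_f(P)^{2t}\geq(2t-1)!!/2$. By Proposition \ref{basic}(c), $\max_P|S_f(P)|\geq\sqrt t/4$, which is of order $\sqrt m$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{exponent}]
Combine Theorem \ref{main} with Proposition \ref{basic}(b).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{stab}]
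Let $N=2^n$, and define the real-linear function $X(v)=\sqrt{2N}\,\mathrm{Re}\langle\psi,v\rangle$. The Clifford group is compact, contains all scalar unitaries, and acts transitively on the stabilizer vectors. Let $v$ follow the invariant probability distribution on these vectors. Then $X(v)$ is symmetric, and $|X(v)|\leq b$, where $b=\sqrt{2NF(\psi)}$. Averaging over the Pauli group shows that $\E|\langle\psi,v\rangle|^2=1/N$, so $\E X(v)^2=1$. Put $M(\beta)=\E\,e^{\beta X(v)}$, and note that $M(\beta)\geq1$.

Let $v_1$ and $v_2$ be the images of $v$ under two independent uniform elements of the Pauli group. Given $v$, they are independent and identically distributed, and each has the same unconditional law as $v$. By Jensen's inequality,
\begin{equation}\label{jensen}
M(\beta/\sqrt2)^2\leq\E\exp\Big\{\beta X\Big(\frac{v_1+v_2}{\sqrt2}\Big)\Big\}.
\end{equation}
We can write $v_2=Av_1$, where $A$ is a uniform Pauli operator independent of $v_1$. With probability $1/N$, $A$ is a scalar multiple of one of the $N$ Pauli operators that fix $v_1$. In that case, $(v_1+v_2)/\sqrt2$ is equally likely to be $\sqrt2v_1$, $e^{i\pi/4}v_1$, $e^{-i\pi/4}v_1$ or $0$.

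Otherwise, $A$ anticommutes with some Hermitian Pauli operator $T$ that fixes $v_1$. One of $A$ and $AT$ is skew-Hermitian; call it $A'$. Then $(I+A')/\sqrt2$ is a Clifford unitary, and it maps $v_1$ to $(v_1+v_2)/\sqrt2$. So this is a stabilizer vector. Its conditional law is Clifford invariant, and hence equals the law of $v$. Thus, \eqref{jensen} becomes
$$M(\beta/\sqrt2)^2\leq M(\beta)+\frac1{4N}\big\{M(\sqrt2\beta)-2M(\beta)+1\big\}=M(\beta)+\frac1{4N}\E\,\varphi(\beta X(v)),$$
where
$$\varphi(x)=\cosh(\sqrt2x)-2\cosh x+1=\sum_{i\geq2}\frac{(2^i-2)x^{2i}}{(2i)!}.$$
The function $\varphi$ increases with $|x|$ and satisfies $\varphi(x/\sqrt2)\leq\varphi(x)/4$. Since $M\geq1$, we get
$$\log M(\beta)\geq2\log M(\beta/\sqrt2)-\frac{\varphi(\beta b)}{4N}.$$
Iterate this inequality, and use that $2^i\log M(2^{-i/2}\beta)\to\beta^2/2$ as $i\to\infty$. For every $\beta>0$, this gives
$$\beta b\geq\log M(\beta)\geq\frac{\beta^2}2-\frac{\varphi(\beta b)}{2N}.$$
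Choose $\beta$ so that $x=\beta b$ equals $\log(4N)/\sqrt2$. Then $\varphi(x)\leq e^{\sqrt2x}/2=2N$, and so $\beta^2\leq2(x+1)$. Since $x\geq0.49(n+2)$, we conclude that
$$NF(\psi)=\frac{b^2}2\geq\frac{x^2}{4(x+1)}\geq\frac{x-1}4\geq\frac n9.\qedhere$$
\end{proof}

\end{document}
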